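\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amsmath, amssymb}
\usepackage{enumitem}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{mainquestion}{The Main Question}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}

\newcommand{\ebf}[1]{\textbf{\emph{#1}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\hat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dbar}{\bar{\partial}}
\newcommand{\ov}{\overline}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inter}{int}

\begin{document}

\title{Mating Quadratic Polynomials with Indifferent Fixed Points}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f_\mu$ and $f_\lambda$ be quadratic polynomials with indifferent fixed points of multipliers $\mu$ and $\lambda$, where $\mu\lambda \neq 1$. We prove that they are conformally mateable whenever their Julia sets are locally connected. No arithmetical condition is imposed on the rotation numbers. This answers a question of Milnor.
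\end{abstract}

\maketitle

\section{The Definition of Mating} \label{sec:def}

A quadratic polynomial with a fixed point of multiplier $\mu$ is affinely conjugate to
\begin{displaymath}
f_\mu(z) := \mu z + z^2.
\end{displaymath}
We are interested in the case $\mu = e^{2\pi i\theta}$ with $\theta \in \R$, when the fixed point $0$ is indifferent with \ebf{rotation number} $\theta$. These maps form the boundary of the main cardioid of the Mandelbrot set. The filled Julia set $K_\mu$ and the Julia set $J_\mu$ of $f_\mu$ are connected.

If $\theta$ is rational, then $J_\mu$ is locally connected. If $\theta$ is irrational, this may or may not be so. We will use the following two consequences of local connectivity.

\begin{thm}[Douady, Sullivan, Brjuno, Yoccoz; see \cite{M1, Yo}] \label{classical}
Suppose that $\theta$ is irrational and $J_\mu$ is locally connected.
\begin{enumerate}[label=(\roman*)]
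\item The point $0$ is the center of a Siegel disk $\Delta$. It is a Jordan domain, and $\partial\Delta$ contains the critical point of $f_\mu$.
\item There is $r_0 > 0$ such that every univalent function on $\{|z| < 1/3\}$ which fixes $0$ with multiplier $\mu$ has a Siegel disk containing $\{|z| < r_0\}$.
\end{enumerate}
\end{thm}

Now let $|\mu| = |\lambda| = 1$, and suppose that $J_\mu$ and $J_\lambda$ are locally connected. The external ray of $f_\mu$ of angle $s \in \R/\Z$ lands at a point $\tau_\mu(s)$, which depends continuously on $s$. The \ebf{ray equivalence} $\sim_{\mathrm{ray}}$ is the equivalence relation on $K_\mu \sqcup K_\lambda$ generated by $\tau_\mu(s) \sim \tau_\lambda(-s)$.

A quadratic rational map $F$ is a \ebf{conformal mating} of $f_\mu$ and $f_\lambda$ if there is a continuous surjection $\Psi : K_\mu \sqcup K_\lambda \to \Ch$ such that:
\begin{enumerate}[label=(\roman*)]
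\item $\Psi(x) = \Psi(y)$ if and only if $x \sim_{\mathrm{ray}} y$;
\item $\Psi$ is conformal in the interiors of $K_\mu$ and $K_\lambda$;
\item $\Psi \circ f_\mu = F \circ \Psi$ on $K_\mu$, and $\Psi \circ f_\lambda = F \circ \Psi$ on $K_\lambda$.
\end{enumerate}
If such a map exists, the two polynomials are \ebf{conformally mateable}. In that case $(K_\mu \sqcup K_\lambda)/\!\sim_{\mathrm{ray}}$ is a sphere.

It is convenient to keep the rays in the picture. Add a circle at infinity to each of the two dynamical planes, and glue the angle $s$ on the first circle to the angle $-s$ on the second. The polynomials combine to a branched double covering
\begin{displaymath}
g : S^2 \to S^2,
\end{displaymath}
their \ebf{formal mating}. Two external rays join up to form a closed arc $\rho_s$ from $\tau_\mu(s)$ to $\tau_\lambda(-s)$, which we call a \ebf{full ray}. The map $g$ sends $\rho_s$ homeomorphically onto $\rho_{2s}$.

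\section{Matings on the Main Cardioid} \label{sec:history}

The candidate for the mating is
\begin{displaymath}
F_{\mu,\lambda}(z) := z\,\frac{z + \mu}{1 + \lambda z}, \hspace{5mm} |\mu|, |\lambda| \leq 1, \hspace{3mm} \mu\lambda \neq 1.
\end{displaymath}
It fixes $0$ and $\infty$ with multipliers $\mu$ and $\lambda$. For $\mu \neq 0$, it is the only quadratic rational map which does so and which also vanishes at $-\mu$. Hence, every quadratic rational map having two distinct fixed points with these multipliers is M\"obius conjugate to $F_{\mu,\lambda}$. We have $F_{\mu,0} = f_\mu$, and $z \mapsto 1/z$ conjugates $F_{\mu,\lambda}$ to $F_{\lambda,\mu}$.

The critical points of $F_{\mu,\lambda}$ are
\begin{displaymath}
c_1 = -\frac{\mu}{1 + \sqrt{1 - \mu\lambda}}, \hspace{8mm} c_2 = -\frac{1 + \sqrt{1 - \mu\lambda}}{\lambda},
\end{displaymath}
where the square root has positive real part. We write $P_i(F_{\mu,\lambda})$ for the closure of the forward orbit of $c_i$, including $c_i$ itself. The two preimages of a point are exchanged by the involution
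\begin{displaymath}
\iota(z) := -\frac{z + \mu}{1 + \lambda z}.
\end{displaymath}
In particular, if $|\mu| = 1$, then $F_{\mu,\lambda}$ is univalent on $\{|z| < 1/3\}$.

The following problem was posed by Milnor \cite[p.~61]{M3}; see also \cite{FY}.

\begin{mainquestion}
Suppose that $|\mu| = |\lambda| = 1$, that $\mu\lambda \neq 1$, and that $J_\mu$ and $J_\lambda$ are locally connected. Are $f_\mu$ and $f_\lambda$ conformally mateable?
\end{mainquestion}

Write $\mu = e^{2\pi i\theta}$ and $\lambda = e^{2\pi i\nu}$. The answer is known to be positive in the following cases.

\begin{thm}[Yampolsky, Zakeri \cite{YZ}] \label{yz}
If $\theta$ and $\nu$ are of bounded type and $\mu\lambda \neq 1$, then $F_{\mu,\lambda}$ is a conformal mating of $f_\mu$ and $f_\lambda$. The boundaries of its two Siegel disks are disjoint quasicircles, each passing through a critical point.
\end{thm}

\begin{thm}[Ha\"issinsky, Tan \cite{HT}] \label{ht}
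If $\theta$ and $\nu$ are rational and $\mu\lambda \neq 1$, then $f_\mu$ and $f_\lambda$ are conformally mateable.
\end{thm}

\begin{thm}[Fu, Yang \cite{FY}]
If $\theta$ is of bounded type and $\nu$ is rational, then $f_\mu$ and $f_\lambda$ are conformally mateable.
\end{thm}

In addition, G.~Zhang has announced a positive answer when the partial quotients of both $\theta$ and $\nu$ satisfy the condition $\log a_n = O(\sqrt{n})$ of Petersen and Zakeri \cite{PZ}; see \cite{Zh} and \cite{FY}. Siegel polynomials of bounded type have also been mated with the basilica by J.~Yang \cite{Ya}, and with post-critically finite polynomials by Fu and Y.~Zhang \cite{FZ}.

In all of these works on Siegel disks, the control of the boundary comes from a surgery on a circle map, and the surgery requires an arithmetical condition. The main question assumes local connectivity and nothing else.

\section{Matings without Arithmetical Conditions} \label{sec:results}

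By theorem \ref{ht} and symmetry, it is enough to treat the case when $\theta$ is irrational. We prove the following two results.

\begin{thma}
Suppose that $|\mu| = |\lambda| = 1$, that $\mu\lambda \neq 1$, and that $J_\mu$ and $J_\lambda$ are locally connected. Suppose also that $\mu$ is not a root of unity. Let $\Delta$ and $\mathcal{S}_0$ be the Siegel disks of $f_\mu$ and $F_{\mu,\lambda}$ centered at $0$. Then there is a quasisymmetric homeomorphism $\ov{\Delta} \to \ov{\mathcal{S}_0}$ which is conformal in $\Delta$ and conjugates $f_\mu$ to $F_{\mu,\lambda}$. In particular, $\partial\mathcal{S}_0$ is a Jordan curve passing through $c_1$.
\end{thma}

\begin{thmb}
Under the same hypotheses, $F_{\mu,\lambda}$ is a conformal mating of $f_\mu$ and $f_\lambda$, and it is the only one up to M\"obius conjugacy. Its Julia set is locally connected.
\end{thmb}

\begin{cor}
The answer to the main question is positive in every case.
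\end{cor}

The starting point is the strategy of \cite{Ya}, which builds on \cite{P, YZ, AY}. The candidate has no external rays, so puzzle pieces are cut out along preimages of its Fatou components, called bubbles. Mateability is then deduced from a shrinking theorem for these pieces. In \cite{Ya} the shrinking comes from bounds for a Blaschke product model. Here we import it from the polynomial itself.

To do so, we deform $f_\mu$ to $F_{\mu,\lambda}$ through the maps $F_{\mu,t\lambda}$, $0 \leq t \leq 1$. The dilatation of the natural conjugacies blows up as $t \to 1$. Nevertheless, we show that the points whose orbits stay near the Siegel disk move with uniformly bounded distortion (proposition \ref{velocity}). This is the main new estimate. Since the sides of our pieces run inside bubbles, they are carried along by the motion.

The estimate requires the two critical orbits to stay apart. We obtain this from a recent theorem of Dudko and Luo \cite{DLu}, stated as theorem \ref{dl} below. It rests on the pseudo-Siegel bounds of \cite{DLy, DLuLy}, and it is the only result we use that is still in preprint form.

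Several other ideas are borrowed. The pullback of vector fields in section \ref{sec:motion} is a variant of the infinitesimal pullback argument of \cite{ALM}. For bounded type, a statement similar to our shrinking theorem was proved by a different method in \cite{WYZZ}. The passage to the limit in section \ref{sec:final} follows Rees and Shishikura \cite{S2}. A quasiconformal equivalence in the spirit of theorem A, for renormalization towers of polynomials, appears in \cite{DLL}; we do not use it.

From section \ref{sec:radius} on, $\mu$ and $\lambda$ are fixed as in theorem A, and
\begin{displaymath}
F := F_{\mu,\lambda}, \hspace{8mm} F_t := F_{\mu,t\lambda}.
\end{displaymath}
By theorem \ref{classical}, $F$ has a Siegel disk $\mathcal{S}_0$ at $0$. The point $\infty$ is either parabolic or the center of a Siegel disk $\mathcal{S}_\infty$. By the theorems of Sullivan and Shishikura \cite{M1, S1}, every point of the Fatou set eventually lands in one of these Siegel disks or converges to the parabolic point. The Julia set of a quadratic rational map is either connected or totally disconnected \cite[\S 8]{M2}. Since $J(F)$ contains the continuum $\partial\mathcal{S}_0$, it is connected.

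Distances in the dynamical plane of $F$ are spherical, except in section \ref{sec:motion}, where they are Euclidean.

\section{A Priori Bounds for the Critical Orbits} \label{sec:bounds}

\subsection{For indifferent multipliers}

An irrational number is \ebf{eventually golden mean} if all but finitely many of its partial quotients are equal to $1$. Let $\theta, \nu \in (0,1)$ be two such numbers with $\theta + \nu \neq 1$. By theorem \ref{yz}, the closed Siegel disks of $F_{\mu,\lambda}$ are separated by an annulus $\mathbb{A}$, the complement of their union.

A \ebf{cross arc} is an arc in $\mathbb{A}$ joining its two boundary curves. A \ebf{pullback sequence} is a sequence of cross arcs $\gamma_0, \ldots, \gamma_n$ such that $F_{\mu,\lambda}$ maps $\gamma_{i+1}$ homeomorphically onto $\gamma_i$. It is \ebf{laminally disjoint} if for all $i \neq j$ there are disjoint cross arcs $\tilde\gamma_i$ and $\tilde\gamma_j$ with $\tilde\gamma_i \cap \gamma_i = \tilde\gamma_j \cap \gamma_j = \varnothing$.

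\begin{thm}[Dudko, Luo \cite{DLu}] \label{dl}
For every $N$ there is $m > 0$ with the following property. If $\theta$ and $\nu$ are as above, and every laminally disjoint pullback sequence has $n \leq N$, then the modulus of $\mathbb{A}$ is at least $m$.
\end{thm}

This is \cite[Theorem C]{DLu} for the hyperbolic component of $z^2$; see Definitions 1.3 and 1.5 there. The hypothesis bounds what they call the pulled-off constant. The conclusion follows from their bound on the arc degeneration, because pseudo-Siegel disks contain the closed Siegel disks. The application to this hyperbolic component is also due to them \cite[\S 1.5]{DLu}. For completeness, we verify the hypothesis and derive the form that we need. Write $\|\cdot\|$ for the distance to $\Z$.

\begin{lem} \label{pulloff}
Every laminally disjoint pullback sequence has $n \leq C/\|\theta + \nu\|$, where $C$ is an absolute constant.
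\end{lem}

\begin{proof}
Parametrize the two boundary curves of $\mathbb{A}$ by $\R/\Z$, in the same direction, so that the critical values are at $0$ and the map acts by the translations by $\theta$ and $\theta' := 1 - \nu$. In the universal cover, a cross arc has a pair of end points $(x,y) \in \R^2$, defined up to a common integer translation. Fix a cross arc $\ell$ joining the critical values, and normalize so that it has end points $(0,0)$.

The algebraic intersection number of cross arcs with distinct end points $(x,y)$ and $(a,b)$ is $\lfloor y - b \rfloor - \lfloor x - a \rfloor$. Put $M(\gamma) := \lfloor y \rfloor - \lfloor x \rfloor$. The values of $M$ on disjoint arcs differ by at most $1$. Hence, its values on our sequence differ by at most $3$.

At most two arcs of the sequence end at a critical value. After cutting the sequence into three parts, we may assume that none does. Choose end points $(x_i, y_i)$ for $\gamma_i$ so that
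\begin{displaymath}
x_{i+1} = x_i - \theta, \hspace{8mm} y_{i+1} = y_i - \theta' + m_i, \hspace{8mm} m_i \in \Z.
\end{displaymath}
The preimage of $\ell$ consists of two cross arcs, with end points $(-\theta, -\theta' + k')$ and $(-\theta, -\theta' + k'')$ for some integers $k'$ and $k''$. The intersections of $\gamma_i$ with $\ell$ correspond to those of $\gamma_{i+1}$ with these two arcs. Thus
\begin{displaymath}
M(\gamma_i) = 2\big(M(\gamma_i) + m_i\big) - k' - k''.
\end{displaymath}
Setting $M_i := M(\gamma_i) - k' - k''$, we obtain for $i < n$
\begin{displaymath}
M_i = -2m_i, \hspace{8mm} M_{i+1} = \tfrac{1}{2}M_i + d_i, \hspace{8mm} d_i \in \{-1, 0, 1\}.
\end{displaymath}
As $|M_1 - M_0| \leq 3$, this gives $|M_0| \leq 8$. It also shows that whenever two consecutive terms of the even sequence $M_0, \ldots, M_{n-1}$ differ, the second is smaller in absolute value. So the sequence consists of at most five constant runs.

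Along a run, $y_i - x_i$ stays in an interval of length $2$. At each step it changes by the same amount $\theta - \theta' + m_i$, whose absolute value is at least $\|\theta + \nu\|$. The bound follows.
\end{proof}

\begin{cor} \label{torus}
For every $\epsilon > 0$ there is $\delta > 0$ such that if $|\mu| = |\lambda| = 1$ and $|\mu\lambda - 1| > \epsilon$, then
\begin{displaymath}
\dist\big(F_{\mu,\lambda}^j(c_1), F_{\mu,\lambda}^k(c_2)\big) \geq \delta \hspace{5mm} \text{for all } j, k \geq 0.
\end{displaymath}
\end{cor}

\begin{proof}
Suppose first that both rotation numbers are eventually golden mean. The modulus of $\mathbb{A}$ is then bounded below. Each closed Siegel disk contains $0$ or $\infty$ together with a critical point, and $1/3 < |c_i| < 3$. So both disks have definite diameter, and hence lie at a definite distance from each other. They contain the two critical orbits. For fixed $j$ and $k$, the inequality extends to the remaining parameters by continuity.
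\end{proof}

\subsection{Along a radius} \label{sec:radius}

Let $|b| < 1$. One critical point of $F_{\mu,b}$ is attracted to $\infty$. The other is not, because of the Siegel disk at $0$. Being attracted is an open condition, and $c_2 = \infty$ when $b = 0$. So the attracted point is always $c_2$.

The complement of the basin of $\infty$ is therefore the filled Julia set of a quadratic-like restriction of $F_{\mu,b}$. By the straightening theorem \cite{DH}, this restriction is hybrid equivalent to $f_\mu$. In particular, the Siegel disk of $F_{\mu,b}$ is a Jordan domain bounded by $P_1(F_{\mu,b})$. It contains $\{|z| < r_0\}$. We denote the Siegel disk of $F_t$ by $\Delta_t$.

\begin{prop} \label{separation}
There is $\delta > 0$ such that for all $0 \leq t < 1$, the spherical distance between $\ov{\Delta_t}$ and $P_2(F_t)$ is at least $\delta$.
\end{prop}

\begin{proof}
For $j, k \geq 0$ and $b \in \D$, let
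\begin{displaymath}
u(b) := \log\frac{2}{r_0} - \log\left| \frac{1}{F_{\mu,b}^j(c_1)} - \frac{1}{F_{\mu,b}^k(c_2)} \right|.
\end{displaymath}
The two orbits avoid $\{|z| < r_0\}$ and never meet. Hence, $u$ is a non-negative harmonic function. Since $K_\mu \subset \{|z| \leq 2\}$, we have $u(0) \leq \log(4/r_0)$.

Let $I \subset \partial\D$ be a short open arc around $\lambda$. By corollary \ref{torus}, $u$ extends continuously to $I$, and is bounded there by a constant $C_0$ independent of $j$ and $k$. Now $u$ is the Poisson integral of a positive measure of mass $u(0)$, whose density on $I$ is at most $C_0$. The Poisson kernel of the point $t\lambda$ is bounded on $\partial\D \setminus I$, uniformly in $t$. Thus $u(t\lambda)$ is bounded independently of $j$, $k$ and $t$.

It follows that $\partial\Delta_t = P_1(F_t)$ stays at a definite distance from $P_2(F_t)$. The latter set lies outside $\ov{\Delta_t}$, and the result follows.
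\end{proof}

Since $\infty \in P_2(F_t)$, the disks $\Delta_t$ are uniformly bounded in $\C$.

\begin{lem} \label{limits}
Suppose that $t_n \to 1$, and that $\ov{\Delta_{t_n}} \to L_1$ and $P_2(F_{t_n}) \to L_2$ in the Hausdorff topology.
\begin{enumerate}[label=(\roman*)]
\item The sets $L_1$ and $L_2$ are disjoint and forward invariant under $F$, with $P_i(F) \subset L_i$ and $\infty \in L_2$. The set $L_1$ is a continuum containing $\mathcal{S}_0$.
\item We have $\partial\mathcal{S}_0 \subset P_1(F)$. If $\lambda$ is not a root of unity, then $\partial\mathcal{S}_\infty \subset P_2(F)$.
\item Every component of $\Ch \setminus L_1$ that meets $L_2$ also meets $J(F)$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The continuum $L_1$ contains $0$ and $c_1 \notin \mathcal{S}_0$. So it meets every invariant circle of $\mathcal{S}_0$. Being closed and invariant, it contains all of them. The other claims follow from proposition \ref{separation} and continuity.

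(ii) The boundary of a Siegel disk lies in $P_1(F) \cup P_2(F)$, and $\partial\mathcal{S}_0 \subset L_1$ is disjoint from $P_2(F)$. The second claim is the first one applied to $F_{\lambda,\mu}$.

(iii) Suppose that such a component $W$ lies in the Fatou set, and pick $z \in W \cap L_2$. Let $W_j$ be the component of $\Ch \setminus L_1$ containing $F^j(z) \in L_2$. The open set $F^j(W)$ has its boundary in $F^j(\partial W) \subset L_1$. Hence it contains $W_j$, and so $W_j$ lies in the Fatou set.

The orbit of $z$ cannot enter $\mathcal{S}_0 \subset L_1$. If it converges to the parabolic point $\infty \notin L_1$, then $W_j$ contains this point of $J(F)$ for large $j$, which is a contradiction. Finally, suppose that $F^j(z) \in \mathcal{S}_\infty$. The continuum $L_1$ contains $0$ and misses $\partial\mathcal{S}_\infty$ by (ii). So $\ov{\mathcal{S}_\infty} \subset W_j$, which is again a contradiction.
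\end{proof}

\section{The Motion of the Siegel Disk and the Proof of Theorem A} \label{sec:motion}

The maps $F_t$ with $0 < t < 1$ are obtained from one another by stretching. Pull back the Beltrami form of $w \mapsto w|w|^{s-1}$ by the Koenigs function of $F_{1/2}$ at $\infty$, and extend it by zero outside the basin. The solution of the Beltrami equation which fixes $0$, $-\mu$ and $\infty$ conjugates $F_{1/2}$ to a map with multipliers $\mu$ and $2^{-s}\lambda$. That map is $F_t$ with $t = 2^{-s}$. Call the conjugacy $H_t$, and let
\begin{displaymath}
h_t : K_\mu \to \C, \hspace{8mm} h_t \circ f_\mu = F_t \circ h_t,
\end{displaymath}
be the hybrid conjugacy from $f_\mu$ to $F_{1/2}$ followed by $H_t$. Each $h_t$ is quasisymmetric, and conformal in the interior of $K_\mu$.

A continuous vector field $\xi$ on $\Ch$ is \ebf{quasiconformal} if its distributional derivative $\dbar\xi$ is bounded. Such a field has modulus of continuity $O(r\log(1/r))$. This implies two standard facts (see e.g.\ \cite{ALM}).
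\begin{enumerate}[label=(V\arabic*)]
\item If $\xi$ vanishes at a critical value of $F_t$, then $F_t^*\xi := (\xi \circ F_t)/F_t'$ is quasiconformal near the corresponding critical point, and vanishes at that point. Moreover, $|\dbar F_t^*\xi| = |\dbar\xi| \circ F_t$ almost everywhere.
\item If $\xi$ vanishes at $\infty$, and $x, y, z \in \C$ are distinct, then
\begin{displaymath}
\xi[x,y,z] := \frac{\xi(x) - \xi(y)}{x - y} - \frac{\xi(x) - \xi(z)}{x - z} = -\frac{1}{\pi}\int_\C q \, \dbar\xi,
\end{displaymath}
where the integral is with respect to area, and
\begin{displaymath}
q(\zeta) := \frac{y - z}{(\zeta - x)(\zeta - y)(\zeta - z)}.
\end{displaymath}
\end{enumerate}
An affine change of variable and a direct estimate give
\begin{equation} \label{qnorm}
\int_\C |q| \leq C\left(1 + \left|\log\left|\frac{x - y}{x - z}\right|\right|\right).
\end{equation}

By the Ahlfors--Bers theorem, the velocity $\xi_t := (\partial_t H_t) \circ H_t^{-1}$ is a quasiconformal vector field. It vanishes at $0$ and $\infty$, and $\dbar\xi_t = 0$ almost everywhere outside the basin of $\infty$. Differentiating the conjugacy equation, we get
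\begin{equation} \label{cohom}
F_t^*\xi_t = \xi_t + w_t, \hspace{8mm} w_t(z) := \frac{\partial_t F_t(z)}{F_t'(z)} = -\frac{\lambda z^2(z + \mu)}{t\lambda z^2 + 2z + \mu}.
\end{equation}
The norm of $\dbar\xi_t$ is of order $1/(1-t)$. The next result shows that this is not felt near the Siegel disk.

\begin{prop} \label{velocity}
There exist $t_1 < 1$, $\delta_1 > 0$ and $C$ with the following property. Let $t_1 \leq t < 1$, and let $Q \supset \ov{\Delta_t}$ be a compact subset of the $\delta_1$-neighborhood of $\ov{\Delta_t}$ with $F_t(Q) \subset Q$. Then for all distinct $x, y, z \in Q$,
\begin{equation} \label{triple}
\big|\xi_t[x,y,z]\big| \leq C\left(1 + \left|\log\left|\frac{x - y}{x - z}\right|\right|\right).
\end{equation}
\end{prop}

\begin{proof}
Otherwise, there are $t_n \to 1$ and sets $Q_n$ as above, lying in the $1/n$-neighborhood of $\ov{\Delta_{t_n}}$, for which the best constant in \eqref{triple} tends to infinity. Pass to a subsequence so that lemma \ref{limits} applies. Then $Q_n \to L_1$. We will bound the best constant for all large $n$. Below we write $t = t_n$ and $Q = Q_n$, and $C_1, C_2$ denote constants independent of $n$, $x$, $y$ and $z$.

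\vspace{2mm}
\noindent\emph{Step 1: a cut-off function.} Finitely many components $W$ of $\Ch \setminus L_1$ meet $L_2$, and they are simply connected. By lemma \ref{limits}, we can choose in each of them a closed Jordan disk whose interior contains $L_2 \cap W$ and a point of $J(F)$. Since $J(F)$ is connected and meets $L_1$, the boundary of this disk meets $J(F)$.

Let $\chi$ be a smooth function which is $0$ on these disks, and $1$ outside thin collars of them. Let $S$ be the union of the closed collars. Then $S$ is a compact subset of
\begin{displaymath}
G := \Ch \setminus (L_1 \cup L_2) \subset \C,
\end{displaymath}
it contains the support of $\dbar\chi$, and each of its finitely many components meets $J(F)$. For large $n$, we have $\chi = 1$ near $Q$ and $\chi = 0$ near $P_2(F_t)$. The poles of $w_t$ are $c_1$ and $c_2$, so $|w_t\,\dbar\chi| \leq C_1$.

\vspace{2mm}
\noindent\emph{Step 2: counting the visits to $S$.} We claim that
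\begin{equation} \label{visits}
\sum_{j=0}^\infty \int_{F_t^{-j}(S)} |q| \leq C_2 \int_\C |q|.
\end{equation}
The left hand side is the integral over $S$ of
\begin{displaymath}
\sigma(\zeta) := \sum_{j=0}^\infty \ \sum_{F_t^j(u) = \zeta} \frac{|q(u)|}{|(F_t^j)'(u)|^2}.
\end{displaymath}

Let $B$ be a round disk whose concentric double $2B$ is compactly contained in $G$. For large $n$, $2B$ misses $Q \cup P_2(F_t)$. This set is forward invariant, and contains both critical values as well as $x$, $y$, $z$ and $\infty$. So all inverse branches of all iterates of $F_t$ are univalent on $2B$, and omit these four points. By the Koebe theorem, each term of $\sigma$ varies by at most a universal factor on $B$. Hence, so does $\sigma$.

Each component of $S$ meets $J(F)$, on which the iterated preimages of $0$ accumulate. So the component of $G$ containing it also contains a small closed disk $B'$ with $F^m(B') \subset \{|z| < r_0\}$ for some $m \geq 1$. For large $n$, we have $F_t^m(B') \subset \Delta_t$ and $B' \cap \Delta_t = \varnothing$. Thus no orbit of $F_t$ visits $B'$ more than $m$ times, and
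\begin{displaymath}
\int_{B'} \sigma = \sum_{j=0}^\infty \int_{F_t^{-j}(B')} |q| \leq m\int_\C |q|.
\end{displaymath}
Cover $B'$ and the given component of $S$ by a fixed finite connected family of disks $B$ as above. The distortion bound on these disks yields \eqref{visits}.

\vspace{2mm}
\noindent\emph{Step 3: pulling back.} Define
\begin{displaymath}
\xi^{(0)} := \chi\xi_t, \hspace{8mm} \xi^{(k+1)} := F_t^*\xi^{(k)} - \chi w_t.
\end{displaymath}
By \eqref{cohom},
\begin{displaymath}
\xi^{(k+1)} - \xi_t = F_t^*(\xi^{(k)} - \xi_t) \ \text{ near } Q, \hspace{8mm} \xi^{(k+1)} = F_t^*\xi^{(k)} \ \text{ near } P_2(F_t).
\end{displaymath}
The sets $Q \ni c_1$ and $P_2(F_t) \ni c_2$ are forward invariant. By (V1) and induction, every $\xi^{(k)}$ is a quasiconformal vector field which equals $\xi_t$ on $Q$ and vanishes on $P_2(F_t)$. Moreover,
\begin{displaymath}
|\dbar\xi^{(k)}| \leq |\dbar\xi^{(0)}| \circ F_t^k + C_1\sum_{j<k} \mathbf{1}_S \circ F_t^j.
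\end{displaymath}
Since $\xi_t[x,y,z] = \xi^{(k)}[x,y,z]$, (V2) and \eqref{visits} give
\begin{displaymath}
\pi\big|\xi_t[x,y,z]\big| \leq \int_\C |q| \cdot |\dbar\xi^{(0)}| \circ F_t^k + C_1C_2\int_\C |q|.
\end{displaymath}

Keep $t$ fixed and let $k \to \infty$. In the basin of $\infty$, the first integrand is eventually zero at each point, because $\chi$ vanishes near $\infty$. Its integral over the basin tends to $0$ by dominated convergence. Outside the basin, $\dbar\xi^{(0)} = \xi_t\,\dbar\chi$ is bounded and supported in $S$. So the rest of the first integral is at most a constant times $\int_{F_t^{-k}(S)}|q|$, which tends to $0$ by \eqref{visits}. Together with \eqref{qnorm}, this proves \eqref{triple} with a constant independent of $n$.
\end{proof}

For $r > 0$, consider the compact forward invariant set
\begin{displaymath}
E := \{x \in K_\mu \ | \ \dist(f_\mu^j(x), \ov{\Delta}) \leq r \text{ for all } j \geq 0\}.
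\end{displaymath}

\begin{prop} \label{motion}
Let $r$ be sufficiently small. As $t \to 1$, the maps $h_t$ converge uniformly on each of the sets $f_\mu^{-n}(E)$, $n \geq 0$. The limit $h$ is an embedding of each of these sets, and $h \circ f_\mu = F \circ h$. It is quasisymmetric on $E$, and $h(E) \cap P_2(F) = \varnothing$.
\end{prop}

\begin{proof}
We may take $\delta_1$ so small that the $\delta_1$-neighborhood of $\ov{\Delta_t}$ stays at a definite spherical distance from $P_2(F_t)$. Let $t$ and $Q$ be as in proposition \ref{velocity}.

We have $\xi_t(0) = 0$, and $\xi_t(c_1) = \partial_t c_1$ is bounded. Applying \eqref{triple} to the triple $(0, x, c_1)$ shows that $\xi_t$ is uniformly bounded on $Q$. Next, given $x \neq y$ in $Q$, choose $z \in \{0, c_1\}$ with $|x - z| \geq 1/6$. Using \eqref{triple} if $z \neq y$, and the bound on $\xi_t$ in either case, we obtain
\begin{equation} \label{loglip}
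|\xi_t(x) - \xi_t(y)| \leq C'|x - y|\big(1 + \big|\log|x - y|\big|\big).
\end{equation}

Suppose that $h_t(E)$ lies in the $\delta_1$-neighborhood of $\ov{\Delta_t}$ for all $t \in [t_1, t_2]$. Then \eqref{loglip} applies to $Q = h_t(E)$. By Gronwall's inequality, for distinct $x, y \in E$ the quantity
\begin{displaymath}
1 + \big|\log|h_t(x) - h_t(y)|\big|
\end{displaymath}
changes by a factor of at most $e^{C'}$ over $[t_1, t_2]$. Every point of $E$ is within $r$ of $\ov{\Delta}$, and $h_{t_1}$ is uniformly continuous. So if $r$ is small enough, independently of $t_2$, then $h_t(E)$ in fact lies in the $\delta_1/2$-neighborhood of $\ov{\Delta_t}$ for $t \in [t_1, t_2]$. By continuity in $t$, this holds for all $t \in [t_1, 1)$.

The velocity is thus uniformly bounded on $h_t(E)$, and $h_t$ converges uniformly on $E$. The Gronwall bound shows that the limit $h$ is injective, and the choice of $\delta_1$ shows that $h(E)$ misses $P_2(F)$. The left hand side of \eqref{triple} bounds the derivative of
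\begin{displaymath}
\log\left|\frac{h_t(x) - h_t(y)}{h_t(x) - h_t(z)}\right|.
\end{displaymath}
So a second application of Gronwall's inequality shows that $h \circ h_{t_1}^{-1}$ is quasisymmetric on $h_{t_1}(E)$. Hence, $h$ is quasisymmetric on $E$.

Now assume that $h_t$ converges uniformly on $f_\mu^{-n}(E)$ to an embedding, and let $x \in f_\mu^{-n-1}(E)$. Then $F(h_t(x)) \to h(f_\mu(x))$, uniformly in $x$. So for $t_2$ close to $1$, the connected set $\{h_t(x) \ | \ t \geq t_2\}$ lies in a component of the preimage under $F$ of a small disk. These components are uniformly small, which proves uniform convergence.

Suppose that $h(x) = h(y)$ with $x \neq y$. By the induction hypothesis, $f_\mu(x) = f_\mu(y)$. So $h_t(x)$ and $h_t(y)$ are exchanged by the involution of $F_t$, and their common limit is a critical point of $F$. It is not $c_2$, since its orbit enters $h(E)$. So it is $c_1$. By the induction hypothesis again, $f_\mu(x)$ is the critical value of $f_\mu$. This forces $x = y$, a contradiction.
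\end{proof}

\begin{proof}[Proof of theorem A]
The map $h$ is a quasisymmetric conjugacy on $\ov{\Delta}$. It is conformal in $\Delta$, as an injective limit of conformal maps. Thus $h(\Delta)$ is an invariant subdisk of $\mathcal{S}_0$. Its boundary contains the critical point $c_1$, so $h(\Delta) = \mathcal{S}_0$.
\end{proof}

\section{The Construction of Bubbles and Puzzle Pieces} \label{sec:puzzle}

\subsection{For the polynomials}

Let $f$ be either $f_\mu$ or $f_\lambda$. A \ebf{bubble} of $f$ is a bounded Fatou component. We first define a compact set called the \ebf{core} of $f$.

\vspace{2mm}
\noindent\emph{The Siegel case.} The core is the closed Siegel disk $\ov{\Delta}$. We recall the standard structure of the bubbles (see \cite{YZ, Ya}). They are Jordan domains, and $f$ is injective on the closure of each of them. Two closed bubbles meet in at most one point, which is then an iterated preimage of the critical point $c$. The iterated preimages of $c$ are dense in $\partial\Delta$, and a second bubble is attached at each of them. The \ebf{bubble tree}
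\begin{displaymath}
T_n := f^{-n}(\ov{\Delta})
\end{displaymath}
is a connected union of finitely many closed bubbles. The critical value $v$ lies in only one of these, so $T_n \setminus \{v\}$ is path connected.

\vspace{2mm}
\noindent\emph{The parabolic case.} If $\lambda$ has order $p$, there is one cycle of $p$ immediate basins. Let $\Phi$ be the Fatou coordinate on their union, normalized by $\Phi \circ f = \Phi + 1$ and $\Phi(v) = 0$. Its critical values lie in $\{-1, -2, \ldots\}$. So each immediate basin contains an attracting petal which $\Phi$ maps conformally onto $\{\operatorname{Re} w > -1\}$, and one of these petals contains $v$ (see \cite[\S 10]{M1}). The core consists of the fixed point and the parts of these $p$ petals where $\operatorname{Re}\Phi \geq -1/2$. It is a union of $p$ closed Jordan disks meeting only at the fixed point, and its interior contains the orbit of $v$.

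\vspace{2mm}
In both cases, the core $Y_f$ is a forward invariant, non-separating continuum containing $v$. Every point of every bubble eventually lands in its interior.

Choose an external ray $R$ landing on $Y_f$. The domain $V_R := \C \setminus (Y_f \cup R)$ is simply connected and contains no critical values of the iterates of $f$. Let $U$ be the disk bounded by a fixed equipotential. A \ebf{puzzle piece of level $n$} is a component of $f^{-n}(U \cap V_R)$.

\begin{prop} \label{polypuzzle}
\hspace{1mm}
\begin{enumerate}[label=(\roman*)]
\item A point of the Julia set whose orbit avoids $Y_f$ is the landing point of exactly one external ray.
\item In the Siegel case, the diameters of the puzzle pieces of level $n$ tend to $0$ uniformly as $n \to \infty$.
\end{enumerate}
\end{prop}

\begin{proof}
A piece $P$ of level $n$ is the image of $U \cap V_R$ under a univalent branch of $f^{-n}$. So it meets the basin of infinity in a single sector, of angular width $2^{-n}$, cut off by the $n$th preimage of the equipotential.

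A point as in (i) lies in a piece of every level, and every ray landing at it passes through the sector of that piece. This proves (i).

By local connectivity, the diameters of the sectors tend to $0$ uniformly. Since $P$ is open, every point of the Julia set in $P$ lies in the closure of its sector. Suppose that $P$ meets a bubble $B$. Then $f^n(B) \neq \Delta$, so $U \cap V_R$ contains all of $\ov{f^n(B)}$ except possibly one point. Therefore $P$ contains all of $\partial B$ except possibly one point. It follows that $P$ lies in the closed convex hull of its sector, which proves (ii).
\end{proof}

\subsection{For the candidate mating}

Let $Y_1, Y_2 \subset S^2$ be the cores of $f_\mu$ and $f_\lambda$, and put $Y := Y_1 \cup Y_2$. We define their counterparts $X_1, X_2$ for $F$, together with a conjugacy $\phi : Y \to X := X_1 \cup X_2$.

Let $X_1 := \ov{\mathcal{S}_0}$, with $\phi = h$ on $Y_1$. If $\lambda$ is not a root of unity, let $X_2 := \ov{\mathcal{S}_\infty}$, and obtain $\phi$ on $Y_2$ from theorem A applied to $F_{\lambda,\mu}$. The two closed disks are disjoint by lemma \ref{limits}.

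If $\lambda$ is a root of unity, then $F$ has just one cycle of immediate basins at $\infty$, because $c_1 \in J(F)$. This cycle contains $c_2$. Define $X_2$ in the same way as $Y_2$, and let $\phi$ match the Fatou coordinates and the critical values. Since the multipliers agree, $\phi$ respects the cyclic order of the petals. Again $X_1 \cap X_2 = \varnothing$.

In both cases, $\phi$ is a homeomorphism which is conformal in the interior of $Y$, and
\begin{displaymath}
A := \Ch \setminus X
\end{displaymath}
is an annulus. We now fix the number $r$ in proposition \ref{motion}, taking it so small that $h(E) \cap X_2 = \varnothing$.

\begin{prop} \label{isotopy}
There is a continuous family of orientation preserving homeomorphisms $\psi_s : S^2 \to \Ch$, $s \geq 0$, such that $\psi_s = \phi$ on $Y$ and
\begin{displaymath}
F \circ \psi_{s+1} = \psi_s \circ g.
\end{displaymath}
For $s \geq n$ we have $\psi_s = \psi_n$ on $g^{-n}(Y)$, and this map is conformal on $g^{-n}(\inter Y)$.
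\end{prop}

\begin{proof}
Extend $\phi$ to an orientation preserving homeomorphism $\psi_0$. It matches the critical values of $g$ with those of $F$. So there are two homeomorphisms $\psi_1$ with $F \circ \psi_1 = \psi_0 \circ g$, and they differ by $\iota$. Removing a critical point does not disconnect $Y_i$. Hence, on each $Y_i$, the map $\psi_1$ is equal to $\phi$ or to $\iota \circ \phi$. Choose $\psi_1$ so that it equals $\phi$ on $Y_1$.

Let $D$ be the Dehn twist about a core curve of the annulus $S^2 \setminus Y$. The preimage of this curve under $g$ is a single essential curve, mapped with degree $2$. So $D$ lifts to a half twist, which is the identity on $Y_1$ and the deck involution on $Y_2$. Replacing $\psi_0$ by $\psi_0 \circ D$ if necessary, we get $\psi_1 = \phi$ on all of $Y$.

Now $\psi_1$ is isotopic rel $Y$ to $\psi_0 \circ D^k$ for some $k \in \Z$. The lift of $D^2$ is isotopic to $D$ rel $Y$. So after replacing $\psi_0$ by $\psi_0 \circ D^{2k}$, the maps $\psi_0$ and $\psi_1$ are isotopic rel $Y$. Lifting this isotopy repeatedly gives the family $\psi_s$. The last assertion follows from $F^n \circ \psi_s = \phi \circ g^n$ on $g^{-n}(Y)$.
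\end{proof}

\begin{lem} \label{agree}
On the bubble tree $T_n$ of $f_\mu$, we have $\psi_n = h$.
\end{lem}

\begin{proof}
This holds for $n = 0$. If it holds for $n - 1$, then $F \circ \psi_n = F \circ h$ on $T_n$. Both $\psi_n$ and $h$ are injective and fix $0$, so both fix $-\mu$. Since $T_{n-1} \setminus \{v\}$ is path connected, every point of $T_n \setminus \{c\}$ is joined to $0$ or to $-\mu$ by a path in $T_n \setminus \{c\}$. The image of this path under $F \circ \psi_n$ avoids both critical values of $F$. The claim follows from uniqueness of path lifting, and from continuity at $c$.
\end{proof}

We next use bubbles to cut off small pieces along the Siegel boundary. Let $x \in \partial\Delta$. Choose a short arc of $\partial\Delta$ containing $x$ in its interior, whose end points are iterated preimages of $c$. Prolong it at each end by a short arc into the bubble attached there. We obtain an arc $\Sigma$, contained in $T_m$ for some $m$. If the two added arcs are short enough, then their first $m$ iterates stay near $\ov{\Delta}$, so that
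\begin{displaymath}
\Sigma \subset E \cap T_m.
\end{displaymath}
Join the two ends of $\Sigma$ by a small closed arc $\kappa \subset \C \setminus \ov{\Delta}$, so that $\Sigma \cup \kappa$ bounds a Jordan domain $P$ disjoint from $\ov{\Delta}$. Since $\partial\Delta$ is a Jordan curve, $P$ can be made to lie in any given neighborhood of $x$. It contains all points outside $\ov{\Delta}$ that are sufficiently close to $x$.

Take for $R$ a ray landing on $\partial\Delta \setminus \{x\}$. If $P$ is small, then $P \subset U \cap V_R$. By proposition \ref{polypuzzle}, the components of $f_\mu^{-n}(P)$ then shrink uniformly as $n \to \infty$. Taking $P$ smaller still to deal with finitely many $n$, we may assume that all of them have diameter less than $r/2$.

We call $\psi_m(P) \subset A$ a \ebf{puzzle piece for $F$} at the point $h(x)$. It contains the intersection of $A$ with a neighborhood of $h(x)$. If $\lambda$ is not a root of unity, pieces at the points of $\partial\mathcal{S}_\infty$ are defined symmetrically.

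A \ebf{lift of order $n$} of a path $\gamma$ is a path $\gamma'$ with $F^n \circ \gamma' = \gamma$.

\begin{thm}[the Shrinking Theorem] \label{shrinking}
There exist $\eta > 0$ and a sequence $\epsilon_n \to 0$ such that if $\gamma$ is a path in $A$ with $\diam\gamma \leq \eta$, then every lift of $\gamma$ of order $n$ has diameter at most $\epsilon_n$.
\end{thm}

\section{The Proof of the Shrinking Theorem}

Call a point of $\Ch$ \ebf{shrinking} if it has a neighborhood $O$ such that the diameters of the lifts of order $n$ of all paths in $O \cap A$ tend to $0$ uniformly. By the Lebesgue number lemma, it suffices to prove that every point of $\ov{A}$ is shrinking.

Let $\Omega$ be the complement of the union of the closed Siegel disks and the closure of the orbits of the critical values. It is an open set containing $A$. The points of $\ov{A} \setminus \Omega$ are those of the Siegel boundaries, together with the parabolic point if there is one. Accordingly, there are three cases.

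\begin{prop} \label{free}
Every point of $\Omega$ is shrinking. Moreover, the following hold for every compact set $\Lambda \subset \Omega$.
\begin{enumerate}[label=(\alph*)]
\item For every $\epsilon > 0$ there is $\epsilon' \in (0, \epsilon)$ such that all lifts, of all orders, of a path in $\Lambda$ of diameter less than $\epsilon'$ have diameter less than $\epsilon$.
\item The diameters of the lifts of order $n$ of a fixed path in $\Lambda$ tend to $0$ uniformly.
\end{enumerate}
\end{prop}

\begin{proof}
On a disk in $\Omega$, all inverse branches of $F^n$ are univalent. The disk is not contained in a rotation domain. By the classical shrinking lemma \cite{LM}, the images of any smaller concentric disk under these branches have diameters tending to $0$ uniformly as $n \to \infty$. In particular, the family of all branches is equicontinuous there. Cover $\Lambda$ by finitely many of the smaller disks.
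\end{proof}

\begin{prop} \label{siegelshrink}
Every point on the boundary of a Siegel disk of $F$ is shrinking.
\end{prop}

\begin{proof}
By symmetry, it suffices to consider $\mathcal{S}_0$. Let $\psi_m(P)$ be a puzzle piece at the given point, with $\partial P = \Sigma \cup \kappa$. We show that the components of $F^{-n}(\psi_m(P))$ shrink uniformly.

Since $F^n \circ \psi_{m+n} = \psi_m \circ g^n$, such a component has the form $\psi_{m+n}(P_n)$, where $P_n$ is a component of $f_\mu^{-n}(P)$. The inverse branch $P \to P_n$ extends to a homeomorphism of the closures. So $P_n$ is a Jordan domain bounded by lifts $\Sigma_n$ and $\kappa_n$ of $\Sigma$ and $\kappa$. The Jordan domain $\psi_{m+n}(P_n)$ is disjoint from $\mathcal{S}_0$, so it is small as soon as its boundary is.

The arc $\psi_{m+n}(\kappa_n)$ is a lift of order $n$ of the fixed compact arc $\psi_m(\kappa) \subset A$. It is uniformly small for large $n$ by proposition \ref{free}(b).

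The other part of the boundary is $h(\Sigma_n)$, by lemma \ref{agree}. Put $\Sigma_j := f_\mu^{n-j}(\Sigma_n)$ for $0 \leq j \leq n$. These arcs have diameter less than $r/2$, and their diameters tend to $0$ uniformly as $j \to \infty$. Each $h(\Sigma_{j+1})$ is a lift of $h(\Sigma_j)$. Let
\begin{displaymath}
\Lambda_0 := \{y \in f_\mu^{-1}(E) \ | \ \dist(y, \ov{\Delta}) \geq r/2\}, \hspace{8mm} \Lambda := h(\Lambda_0).
\end{displaymath}
The compact set $\Lambda$ misses $X_1$, because $h$ is injective. It misses $X_2$, because $F(\Lambda) \subset h(E)$. Thus $\Lambda \subset A$.

Given $\epsilon > 0$, take $\epsilon'$ from proposition \ref{free}(a). Since $h$ is uniformly continuous on $f_\mu^{-1}(E)$, there is $j_0$ such that
\begin{displaymath}
\diam h(\Sigma_j) < \epsilon' \hspace{5mm} \text{whenever } j \geq j_0 \text{ and } \Sigma_j \subset f_\mu^{-1}(E).
\end{displaymath}
Let $n \geq j_0$. If $\Sigma_n \subset E$, then $\diam h(\Sigma_n) < \epsilon$.

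Otherwise, let $j \geq 1$ be the first index with $\Sigma_j \not\subset E$. As $f_\mu(\Sigma_j) \subset E$, the arc $\Sigma_j$ contains a point at distance greater than $r$ from $\ov{\Delta}$. Hence $\Sigma_j \subset \Lambda_0$. If $j \geq j_0$, then $\diam h(\Sigma_n) < \epsilon$ by proposition \ref{free}(a). If $j < j_0$, then $h(\Sigma_j)$ is one of finitely many arcs in $\Lambda$. The same bound then holds for all sufficiently large $n$ by proposition \ref{free}(b).
\end{proof}

\begin{prop} \label{parabolicshrink}
If $\lambda$ is a root of unity, then $\infty$ is shrinking.
\end{prop}

\begin{proof}
This case is standard (compare \cite{FY}). The other preimage $\iota(\infty)$ of $\infty$ lies in $\Omega$. Choose a neighborhood $O'$ of $\infty$ such that $\iota(O')$ lies in a round disk compactly contained in $\Omega$. Let $G_0$ be the local inverse branch of $F$ which fixes $\infty$.

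Let $p$ be the order of $\lambda$. Near $\infty$, the set $X_2$ contains the sectors of opening $\pi/(2p)$ around the attracting directions. So if $O$ is a small neighborhood of $\infty$, then $O \cap A$ lies in sectors of opening $3\pi/(2p)$ around the repelling directions. By the Leau--Fatou theorem, we can choose $O$ so that the iterates of $G_0$ on $O \cap A$ take values in $O'$ and converge uniformly to $\infty$.

A lift of order $n$ of a path $\gamma \subset O \cap A$ is either $G_0^n(\gamma)$, or a lift of order $n - j$ of $\iota(G_0^j(\gamma)) \subset \iota(O')$ for some $1 \leq j \leq n$. In the first case it is small for large $n$. In the second case, if $j$ is large, then $\iota(G_0^j(\gamma))$ is small, and proposition \ref{free}(a) applies. If $j$ is bounded, then $n - j$ is large, and the pullbacks of the disk containing $\iota(O')$ are small, as in the proof of proposition \ref{free}.
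\end{proof}

Propositions \ref{free}, \ref{siegelshrink} and \ref{parabolicshrink} prove theorem \ref{shrinking}. By subdividing paths, we obtain the following.

\begin{cor} \label{families}
For an equicontinuous family of paths in $A$, each parametrized by an interval in $[0,1]$, the diameters of the lifts of order $n$ tend to $0$ uniformly.
\end{cor}

\section{The Proof of Conformal Mateability (Theorem B)} \label{sec:final}

\begin{prop} \label{converge}
As $s \to \infty$, the maps $\psi_s$ converge uniformly to a continuous surjection $\Psi : S^2 \to \Ch$ with $F \circ \Psi = \Psi \circ g$. On $g^{-n}(Y)$ we have $\Psi = \psi_n$.
\end{prop}

\begin{proof}
For $x \in S^2$, call $s \mapsto \psi_s(x)$ the track of $x$. Let $d(a,b)$ be the supremum over $x$ of the diameter of the track over $[a,b]$. If $g^n(x) \in Y$, then the track of $x$ is constant for $s \geq n$. Otherwise, the track of $g^n(x)$ lies in $A$, and the track of $x$ over $[a+n, b+n]$ is a lift of order $n$ of its part over $[a,b]$. By theorem \ref{shrinking},
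\begin{equation} \label{tracks}
d(a,b) \leq \eta \hspace{4mm} \Longrightarrow \hspace{4mm} d(a+n, b+n) \leq \epsilon_n.
\end{equation}

Choose $N \geq 1$ with $\epsilon_N \leq \eta/2$. The tracks over $[0,N]$ are equicontinuous. By corollary \ref{families}, there is $m$ with $d(m, m+N) \leq \eta/2$. If $d(m, m+kN) \leq \eta$, then \eqref{tracks} gives
\begin{displaymath}
d(m, m+(k+1)N) \leq d(m, m+N) + d(m+N, m+(k+1)N) \leq \eta.
\end{displaymath}
By induction, $d(m,b) \leq \eta$ for all $b$. Applying \eqref{tracks} once more, we get $d(m+n, b) \leq \epsilon_n$ for all $b \geq m + n$. So the family is uniformly Cauchy. The properties of the limit follow from proposition \ref{isotopy}.
\end{proof}

\begin{prop} \label{collapse}
The map $\Psi$ is constant on every full ray.
\end{prop}

\begin{proof}
The arcs $\psi_0(\rho_s)$, $s \in \R/\Z$, form an equicontinuous family, and they lie in $A$ except possibly for their end points. The arc $\psi_n(\rho_s)$ is a lift of order $n$ of $\psi_0(\rho_{2^ns})$. By corollary \ref{families}, its diameter tends to $0$.
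\end{proof}

\begin{prop} \label{fibers}
Every fiber of $\Psi$ is a single point of a bubble, a single full ray, or a union of full rays with a common end point.
\end{prop}

\begin{proof}
Let $Z = \Psi^{-1}(z)$. For every $\epsilon > 0$ and all large $n$, the connected set $\psi_n^{-1}(B(z, 2\epsilon))$ contains $Z$ and is contained in $\Psi^{-1}(B(z, 3\epsilon))$. Hence $Z$ is connected.

Suppose that $Z$ contains a point $x$ of a bubble. Then for large $n$, the homeomorphisms $\psi_n$ all agree with $\Psi$ on a fixed open neighborhood $O$ of $x$. They map $S^2 \setminus O$ into the complement of the open set $\Psi(O)$, and so does $\Psi$. Thus $Z = \{x\}$.

Otherwise, by proposition \ref{collapse}, $Z$ is the union of the full rays $\rho_s$ with $s$ in some closed set $\Theta \subset \R/\Z$. By proposition \ref{converge}, $\Psi$ is injective on
\begin{displaymath}
\mathcal{T} := \bigcup_{n=0}^\infty g^{-n}(Y).
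\end{displaymath}
The set $\Theta$ contains no interval. Indeed, if it did, some image $g^n(Z)$ would contain every full ray, and $\Psi$ would be constant on $\partial\Delta \subset \mathcal{T}$. So $\Theta$ is totally disconnected.

The fiber $Z$ contains at most one point $x_0$ of $\mathcal{T}$. By proposition \ref{polypuzzle}(i), distinct full rays can meet only at a point of $\mathcal{T}$. So the rays in $Z$ are disjoint except at $x_0$. Let $\Theta_0$ be the closed set of angles of the rays ending at $x_0$; it is empty if there is no such point.

Suppose that $\Theta$ contains an angle $s \notin \Theta_0$ and a second angle $s'$. Then $s$ has a neighborhood $\Theta'$ which is open and closed in $\Theta$, and which misses $\Theta_0 \cup \{s'\}$. The rays with angles in $\Theta'$ and those with angles in $\Theta \setminus \Theta'$ split $Z$ into two disjoint non-empty compact sets. This is impossible, so either $\Theta$ is a single angle or $\Theta = \Theta_0$.
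\end{proof}

\begin{proof}[Proof of theorem B]
Restrict $\Psi$ to $K_\mu \sqcup K_\lambda$. By proposition \ref{collapse}, the restriction is still onto, and it identifies ray equivalent points. By proposition \ref{fibers}, it identifies no others. This is condition (i) of section \ref{sec:def}. The interiors of the filled Julia sets are exhausted by the sets $g^{-n}(\inter Y)$, so conditions (ii) and (iii) follow from propositions \ref{isotopy} and \ref{converge}. Hence, $F$ is a conformal mating of $f_\mu$ and $f_\lambda$.

The images of the bubbles make up $\bigcup_n F^{-n}(\inter X)$, which is the Fatou set of $F$. By propositions \ref{collapse} and \ref{fibers}, its complement is $J(F) = \Psi(\tau_\mu(\R/\Z))$. As a continuous image of a circle, $J(F)$ is locally connected.

Finally, any other conformal mating is conjugate to $F$ by a homeomorphism which is conformal on an open set, and therefore preserves orientation. Such a conjugacy preserves the multiplier of a Siegel or a parabolic fixed point. So the other mating also has two distinct fixed points with multipliers $\mu$ and $\lambda$, and it is M\"obius conjugate to $F_{\mu,\lambda}$.
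\end{proof}

\end{document}
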